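\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathsf m}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Dense self-avoiding polygons are Brownian in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one strictly self-avoiding polygon on a torus of dimension $d\ge3$, with positive step weights that have Gaussian tails, in the regime where it fills a positive fraction of the volume. We prove that in the infinite-volume limit its finite-dimensional distributions converge, under diffusive scaling, to those of a non-degenerate Brownian motion. This is Flory's ideality hypothesis for the model. The result covers the nearest-neighbour polygon at every supercritical fugacity once arbitrarily weak longer steps are allowed, and Gaussian spatial random permutations conditioned to have one cycle.
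\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda_L$ be the discrete torus of side $L$ in dimension $d\ge3$. We study a self-avoiding polygon in $\Lambda_L$ whose steps are rewarded so strongly that it visits a positive fraction of the sites. Duminil-Copin, Kozma and Yadin \cite{DKY} showed that the nearest-neighbour walk is weakly space filling as soon as its fugacity exceeds the inverse of the connective constant. Betz, Sch\"afer and Taggi \cite{BST} extended this to interacting polygons, in a model that interpolates between the single polygon and spatial random permutations.

These results describe which sites are visited, but not in what order. Flory \cite{Fl} predicted in 1949 that in a dense polymer system the excluded volume is screened, so that a long piece of a chain has the statistics of a random walk. We prove this prediction for polygons with Gaussian step tails, throughout the dense phase and in every dimension $d\ge3$. The self-avoidance is strict, and no parameter has to be small or large.

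\section{The model of a dense self-avoiding polygon}

\subsection{Definitions and results}
Let $L$ be odd and $\Lambda_L=(\Z/L\Z)^d$, with origin $o$. Differences of sites are identified with their shortest representatives in $\Z^d$. Fix step weights with $w(o)=0$ and, for some $\alpha>0$ and $K<\infty$,
\begin{equation}\label{w}
w(z)=w(-z)>0,\qquad \big|\log w(z)+\alpha|z|^2\big|\le K|z|\qquad(z\ne o).
\end{equation}
A \emph{polygon} $\gamma$ is a directed cycle through at least three distinct sites. The weight of a polygon or a walk is the product of $w$ over its steps. Let $Z_m$ be the total weight of the self-avoiding walks in a cube of side $m$ in $\Z^d$. We consider two cases.
\begin{itemize}
\item[(A)] $\PP_L(\gamma)$ is proportional to the weight of $\gamma$, and $\liminf_m m^{-d}\log Z_m>0$. This is the dense phase.
\item[(B)] $\PP_L(\gamma)$ is proportional to the weight of $\gamma$ among the polygons that visit every site.
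\end{itemize}
For $w(z)=e^{-\alpha|z|^2}$, case (B) is the Gaussian spatial random permutation conditioned to have a single cycle.

Case (A) holds whenever the nearest-neighbour steps have weight $x>1/\mu$, where $\mu$ is the connective constant, however small the other weights are. Indeed, nearest-neighbour bridges have growth rate $\mu$ \cite{MS}. So for some $n$ the $n$-step bridges with a suitable fixed endpoint have total weight at least $2$. Alternate them with their mirror images to fill parallel tubes of width $O(n)$, and join consecutive tubes by one longer step.

By Lemma \ref{apriori} below, the laws $\PP_L$ are tight for local convergence. Let $\PP$ be any subsequential limit. It is a translation-invariant law on collections of disjoint bi-infinite self-avoiding paths in $\Z^d$, which we call \emph{strands}. Given that $o$ is visited, let $(X_n)_{n\in\Z}$ be its strand, with $X_0=o$.

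\begin{theorem}\label{main}
Let $d\ge3$ and assume (A) or (B). There is a random, almost surely positive definite matrix $\Sigma$ such that
\[
\big(n^{-1/2}X_{\lfloor nt\rfloor}\big)_{t\ge0}\longrightarrow\big(\Sigma^{1/2}B_t\big)_{t\ge0}
\]
in finite-dimensional distributions, where $B$ is a standard Brownian motion independent of $\Sigma$. If the undirected configuration is ergodic under $\PP$, then $\Sigma$ is deterministic.
\end{theorem}

So a piece of $n$ steps has end-to-end distance of order $\sqrt n$. Although there is only one polygon, it looks locally like a melt of many chains.

\begin{theorem}\label{strands}
Under the same assumptions, $\PP$-almost surely every strand has density zero, and there are infinitely many strands.
\end{theorem}

\subsection{Discussion of the model}
In the dilute regime, convergence to Brownian motion is known for $d\ge5$ \cite{HS}. For the critical honeycomb walk, the exponent $3/4$ has recently been announced \cite{OA}. For lattice permutations and double dimers, reflection positivity gives long-range order and macroscopic loops \cite{Ta,QT,KTW}, but not their shape. In the dense phase the closest results are the space-filling theorems of \cite{DKY,BST}. We know of no earlier proof of Gaussian behaviour for a strictly self-avoiding walk with rapidly decaying steps in dimension three.

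Three things are not proved here.
\begin{itemize}
\item We do not treat the purely nearest-neighbour model. The longer steps are used in Sections \ref{s1} and \ref{s2} to exchange strands that pass near each other.
\item We do not prove tightness in the uniform topology.
\item We do not prove that $\PP$ is unique or ergodic, which is why $\Sigma$ may be random.
\end{itemize}

The proof views the polygon as a uniform Eulerian circuit of a random network. Determinants relate this circuit to the random walk on the directed network. The directions of different strands can be taken independent, and this gives an inequality that bounds the fluctuations of the drift of the walk in terms of themselves. For $d\ge3$ the inequality improves under iteration and yields a central limit theorem for the walk. A concentration estimate transfers the theorem to one increment of a strand. Finally, a positivity property makes the past and the future of a strand asymptotically independent.

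Several ingredients are borrowed. The link between circuits, trees and determinants is the BEST theorem \cite{BEST}, which also underlies the rotor walks of \cite{CGLL}. The halving argument in Proposition \ref{conn} is modelled on Benjamini and Tassion \cite{BT}. Lemma \ref{small} adapts Hutchcroft's use of interlacements \cite{Hu}. The corrector argument in Proposition \ref{clt} follows Kipnis and Varadhan \cite{KV} and Kozma and T\'oth \cite{KT}.

\section{Proofs of the theorems}

Constants $c,C$ do not depend on $L$, and $B(z,r)$ is the Euclidean ball.

\subsection{Long edges and empty cubes}\label{s1}

\begin{lemma}\label{apriori}
Under $\PP_L$, an edge at $o$ has length at least $r$ with probability at most $Ce^{-cr^2}$. A given cube of side $r\le L$ is missed by $\gamma$ with probability at most $Ce^{-cr^3}$.
\end{lemma}

\begin{proof}
Call an edge $uv$ of length $\rho$ \emph{dominant at $u$} if no edge with an endpoint in $B(u,\rho)$ is longer than $2\rho$. Start from an edge at $o$ of length at least $r$, and pass repeatedly to a nearby edge more than twice as long. We reach an edge $uv$ of length $\rho\ge r$ that is dominant at some $u\in B(o,\rho)$. Let $\rho$ be large, and let $B$ be the ball of radius $\rho/100$ about the midpoint of $uv$.

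If some $a\in B$ is not visited, insert it between $u$ and $v$. If some $a\in B$ has both edges of length at most $\rho/100$, remove it, join its two neighbours, and insert it between $u$ and $v$. Otherwise every site of $B$ has an edge of length between $\rho/100$ and $2\rho$. By the pigeonhole principle there are two such edges $aa'$ and $bb'$ with $|a-b|,|a'-b'|\le\rho/1000$, both directed towards the primed end or both away from it. Replace them by $ab$ and $a'b'$, reversing the part in between.

In each case \eqref{w} shows that the weight grows by a factor $e^{c\rho^2}$. For given $\lfloor\rho\rfloor$, each polygon arises in at most $\rho^C$ ways. Summing over $\lfloor\rho\rfloor$ gives the first bound. In case (B) only the last two moves occur, and they preserve the set of visited sites.

The second bound concerns only case (A). Extend the cube to nested cubes $S_t$ of side $t=r,\dots,L$. If $\gamma$ misses $S_r$, then for some $t$ it misses $S_t$ and has a site $u\in S_{t+1}$. Outside an event of probability $Ct^de^{-ct^3}$, the edge $uu'$ leaving $u$ has length at most $t^{3/2}$. Insert between $u$ and $u'$ any self-avoiding walk in a fixed subcube of $S_t$ of side $\lfloor t/2\rfloor$. This multiplies the weight by at least $e^{-Ct^{5/2}}$ times the weight of the walk, and both $\gamma$ and the walk can be recovered. So the remaining probability is at most $e^{Ct^{5/2}}/Z_{\lfloor t/2\rfloor}\le Ce^{-ct^3}$. Sum over $t$.
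\end{proof}

\subsection{The network}\label{s2}
Let each site $u$ independently choose the site $u+z$, with probability proportional to $e^{-|z|}$. Two distinct sites that choose each other form a \emph{block}. Every other site is a block by itself.

Give each edge $uu'$ of $\gamma$ an independent label, uniform in $[0,w(u-u')]$. The edge is \emph{free} if its label is at most $w(y-y')$ for all $y$ in the block of $u$ and all $y'$ in the block of $u'$. A block of two sites is a \emph{junction} if both sites are visited and all their edges are free. An edge inside a block is not free, so a junction has four edges.

Identifying the two sites of each junction gives a multigraph $\cN$, the \emph{network}. Its \emph{nodes} have degree two or four, and we regard the blocks and labels as part of it. A \emph{state} $\sigma$ pairs up the four edges at every junction.

The joint density of the polygon and its labels is constant. Free edges can be reattached to either site of a junction without changing $\cN$. Hence:
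\begin{equation}\label{unif}
\parbox{0.86\textwidth}{Given $\cN$, the state is uniform among the states that form a single circuit. Given also the directions of the edges, it is uniform among those that pair incoming with outgoing edges.}
\end{equation}

For $0<\eps\le1$, \emph{keep} each junction independently with probability $\eps$. Split every other junction into two nodes of degree two, according to its state. Call the result $\cN_\eps$.

\begin{proposition}\label{conn}
Fix $\eps$ and $A$, and let $R\le L/10$. With probability at least $1-CR^{-A}$, all sites of $\gamma$ in $B(o,R)$ are connected by edges of $\gamma$ and kept junctions inside $B(o,2R)$.
\end{proposition}

\begin{proof}
By Lemma \ref{apriori} we may fix $\gamma$ and assume two things in $B(o,3R)$: all edges have length at most $\ell=C(\log R)^{1/2}$, and every cube of side $s=C(\log R)^{1/3}$ meets $\gamma$.

Let $u,v$ be visited sites with $|u-v|\le Cs$ that are not neighbours in $\gamma$. Call $uv$ a \emph{link} if $u$ and $v$ choose each other, their neighbours in $\gamma$ choose themselves, and $\{u,v\}$ is a kept junction. This event depends only on variables within distance $C\ell$ of $u$. By \eqref{w} its probability is at least $c\eps e^{-Cs\ell}=R^{-o(1)}$.

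Divide $B(o,2R)\setminus B(o,R)$ into $C\log R$ shells of equal width, and add the links shell by shell, from the outside inwards. A \emph{cluster} is a component of $\gamma\cap B(o,2R)$ together with the links added so far.

Suppose that at least two clusters reach the ball inside the current shell, and let $H$ be one of them. Both $H$ and some other cluster cross the shell, because $\gamma$ leaves $B(o,2R)$. As there are no empty cubes, every layer of width $C\ell$ in the shell contains sites $u\in H$ and $v\notin H$ with $|u-v|\le Cs$. This gives at least $\sqrt R$ trials, independent of each other and of the earlier links. So $H$ is linked to another cluster that meets the shell, except with probability $\exp(-R^{1/2-o(1)})$.

Take a union bound over $H$. The number of clusters reaching the current ball is then at least halved by each shell, until it equals one. Initially it is at most $CR^d$.
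\end{proof}

We now pass to the limit and regard $\PP$ as the law of a directed network on $\Z^d$ with a state. There are no finite loops, by Lemma \ref{apriori}. Place each node at the lexicographically first of its sites. This moves $X_n$ by a stationary sequence, so it suffices to prove Theorem \ref{main} for the positions of the nodes, which we again call $X_n$.

A directed edge is an \emph{arc}, and $\xi(a)$ is the displacement along the arc $a$. An edge is \emph{located} at the lexicographically first position of its two nodes, whatever its direction. At most four edges are located at one site, and their lengths have all moments.

In a directed network each junction $s$ has two compatible pairings, written $\sigma_s=\pm1$. Let $P_\sigma$ be the matrix that sends each arc to the next one, and let $P$ be its average over independent fair signs. The \emph{random walk} on the arcs has the doubly stochastic matrix $P$. Its Dirichlet form
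\[
\cE(g)=\langle g,(1-P)g\rangle=\tfrac12\sum_{a,b}P(a,b)\big(g(a)-g(b)\big)^2
\]
is a sum of contributions $\cE_v(g)$ of the nodes.

Let $a(z)$ be the edge located nearest to $z$, with a translation-invariant rule for ties. Let $\mathcal S_z$ consist of the edges located at $z$ and the edges $a(z')$ with $|z'-z|\le1$. Write $D_zg$ for the oscillation of $g$ on $\mathcal S_z$.

Let $r_z\ge1$ be the least integer such that $\mathcal S_z$ is connected through nodes in $B(z,r_z)$. It has all moments, by Lemma \ref{apriori} and Proposition \ref{conn}. The Cauchy--Schwarz inequality gives $(D_zg)^2\le Cr_z^d\sum_{v\in B(z,r_z)}\cE_v(g)$. Put
\[
\varrho_z=Cr_z^d\max_{y\in B(z,r_z)}\#\{z':y\in B(z',r_{z'})\}.
\]
This is a stationary field with all moments, it does not depend on the directions, and
\begin{equation}\label{ell}
\sum_z\varrho_z^{-1}(D_zg)^2\le\cE(g).
\end{equation}
The same construction applies to $\cN_\eps$.

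Let $f$ be a finitely supported function on the arcs. Let $\bar f(z)$ and $|f|(z)$ be the sums of $f$ and $|f|$ over the arcs located at $z$. Let $\theta=\nabla\Delta^{-1}\bar f$, a flow on $\Z^d$ with divergence $\bar f$, and set
\[
N(f)=\sum_z\varrho_z\big(|\theta(z)|+|f|(z)\big)^2 .
\]
Replace $g(a)$ by $g(a(z))$ for $a$ located at $z$, and sum by parts. For finitely supported $g$ we get
\begin{equation}\label{dual}
|\langle f,g\rangle|\le C\sum_z\big(|\theta(z)|+|f|(z)\big)D_zg\le C\sqrt{N(f)\,\cE(g)}.
\end{equation}
Note that $|\theta(z)|\le C\sum_y|f|(y)(1+|z-y|)^{1-d}$. Suppose that $|f|(y)$ vanishes outside $B(o,R)$ and is bounded in $L^4$. Then Minkowski's inequality gives
\begin{equation}\label{crude}
\sum_z\big\||\theta(z)|+|f|(z)\big\|_{L^4}^2\le CR^{d+2},\qquad\text{hence}\qquad\EE N(f)\le CR^{d+2}.
\end{equation}

\subsection{States without loops}
Let $\cA$ be a finite set of arcs of a directed network, such that some state has no loop inside $\cA$. We use the following notation.
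\begin{itemize}
\item $\bP_\cA$ is the law of independent fair signs, conditioned to have no loop inside $\cA$. Then $\cA$ splits into paths, and $a\to b$ means that $b$ equals or follows $a$ on one of them.
\item $\m_\cA$ is the law of the fair signs restricted to the states with exactly one loop $\mathcal C$ inside $\cA$, divided by the probability of having none.
\item $G_\cA$ is the Green function of the random walk killed on leaving $\cA$.
\end{itemize}
For a cube $Q$, we also write $Q$ for the set of arcs with both nodes in $Q$. For a path or strand $\eta$, let $f(\eta)=\sum_{a\in\eta}f(a)$. The next lemma is proved in the appendix.

\begin{lemma}\label{det}
Let $Y\subset\cA$.

(i) For $a,b\in\cA$ we have $G_\cA(a,b)=\bP_\cA(a\to b)+\m_\cA(a,b\in\mathcal C)$. Consequently
\[
\bE_\cA\sum_\eta f(\eta)^2\le2\langle f,G_\cA f\rangle .
\]

(ii) Consider a family of sets $S$ of at most $k$ junctions, each junction lying in at most $k$ of the sets. Let $t_S$ be the total variation distance between the laws of $\sigma_S$ under $\bP_\cA$ and $\bP_{\cA\setminus Y}$. Then $\sum_St_S^2\le C_k|Y|$.

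(iii) Let $p$ and $f$ vanish off $Y$ and take values in $[-1,1]$. Let $\pi(y)$ be the first arc after $y$, following the state, that is not in $\cA\setminus Y$. Let $H(y,\cdot)$ be the law of the corresponding arc for the random walk. For $0<\lambda\le1/36$,
\[
\Big|\bE_\cA\sum_{y}p(y)f(\pi(y))-\sum_{y}p(y)Hf(y)\Big|\le9\lambda|Y|+\frac1\lambda\sum_{y\in Y}\log G_\cA(y,y).
\]
\end{lemma}

Taking $g=G_Qf$ in \eqref{dual}, so that $\cE(g)=\langle f,g\rangle$, gives
\begin{equation}\label{green}
\langle f,G_Qf\rangle\le CN(f).
\end{equation}

\begin{lemma}\label{small}
Almost surely, for every arc $a$ and every admissible choice of directions,
\[
\sup_Q\m_Q\big(a\in\mathcal C,\ \mathcal C\not\subset B(o,r)\big)\longrightarrow0\qquad(r\to\infty).
\]
\end{lemma}

\begin{proof}
Let $\kappa=1/40$. Almost surely, $\varrho_z$ and the lengths of the edges located at $z$ are $O((1+|z|)^\kappa)$. Constants in this proof may depend on the network.

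Delete $a$ from $Q$. The \emph{sources} are $a$ and the arcs entering $Q$. The \emph{sinks} are $a$ and the arcs leaving $Q$. A state without loops in $Q\setminus\{a\}$ consists of paths from sources to sinks. Order them by their sources, with $a$ last, and select at each node the arc used by its last passage. The BEST theorem \cite{BEST} states that this is a bijection onto the \emph{forests}: the selections of one outgoing arc per node from which every node is led to a sink.

Let $T$ be the set of nodes that are led to $a$. If the last path ends at $a$, forming a loop $\mathcal C$, then all nodes of $\mathcal C$ are in $T$. By Lemma \ref{det}(i), the number of forests is $G_Q(a,a)$ times the number of states without loops in $Q$. By \eqref{green}, $G_Q(a,a)$ is bounded uniformly in $Q$. So it suffices to show that, in a uniform forest, $T$ is unlikely to meet $B(o,2r)\setminus B(o,r)$.

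Run a random walk from a source until it reaches a sink, and redirect each visited node to the arc by which the walk last left it. This preserves the uniform law on forests, by the Markov chain tree theorem \cite{AT}. Do this with a Poisson number of walks, of mean $t$, from every source. The expected number of walks ending at $a$ is at most $t$, since $P$ is doubly stochastic. If none ends at $a$, then a node belongs to the new $T$ only if its old path $\beta$ led to $a$ and was not visited.

Fix such a path $\beta$, starting outside $B(o,r)$. Let $h(b)$, for $b\in Q\setminus\{a\}$, be the probability that the walk from $b$ visits a node of $\beta$ before a sink, and set $h=0$ elsewhere. Then $(1-P)h$ vanishes on $Q\setminus\{a\}$ except where $h=1$. Hence
\[
\cE(h)=\sum_{b\in Q\setminus\{a\}}(1-P)h(b)=\sum_{b\text{ source}}Ph(b).
\]
So $\beta$ is not visited with probability at most $e^{-t\cE(h)}$.

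Let $f$ be the uniform probability on $\lceil\sqrt r\,\rceil$ arcs of $\beta$ other than $a$ that are located in $B(o,2r)$. Then $\langle f,h\rangle=1$, and
\[
N(f)\le Cr^\kappa\sum_{y,y'}\bar f(y)\bar f(y')(1+|y-y'|)^{2-d+\kappa}\le Cr^{\kappa-1/8}=Cr^{-1/10}.
\]
By \eqref{dual}, $\cE(h)\ge cr^{1/10}$. The probability in question is therefore at most $t+Cr^d\exp(-ctr^{1/10})$. Take $t=r^{-1/20}$.
\end{proof}

\subsection{The Gibbs property and the proof of Theorem \ref{strands}}
Let $Q_M$ be a uniformly chosen cube of side $M$ containing $o$. We first show that for every bounded local function $F$ of the directed network and the state,
\begin{equation}\label{wired}
\EE F=\lim_{M\to\infty}\EE\,\bE_{Q_M}F .
\end{equation}
By \eqref{unif}, the law of the state on the torus given the directed network is $\bP_\cA$, where $\cA$ consists of all arcs but one. Fix a cube $Q$ of side $M$. With probability tending to one as $L\to\infty$, we may choose the missing arc outside $Q$.

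Let $Y$ be the set of arcs of $\cA$ with exactly one node in $Q$. Then $\EE|Y|\le CM^{d-1}$, and under $\bP_{\cA\setminus Y}$ the states in $Q$ have law $\bP_Q$. Apply Lemma \ref{det}(ii) to the translates of a fixed ball inside $Q$. The mean total variation distance, averaged over the translates, is $O(M^{-1/2})$. Translation invariance gives \eqref{wired}.

\begin{proof}[Proof of Theorem \ref{strands}]
Let $f$ be the indicator of the arcs located in $B(o,R)$. Apply \eqref{wired} to the number of pairs of these arcs that are joined by a strand inside a larger ball, and let that ball grow. Lemma \ref{det}(i), \eqref{green} and \eqref{crude} give
\begin{equation}\label{zero}
\EE\sum_\eta f(\eta)^2\le CR^{d+2},
\end{equation}
where the sum is over strands. By Borel--Cantelli along dyadic $R$, $\max_\eta f(\eta)=o(R^d)$ almost surely. So every strand has density zero. By Lemma \ref{apriori} and the ergodic theorem, the visited sites almost surely have positive density.
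\end{proof}

Call a junction \emph{mixed} if its two passages belong to different strands. Equivalently, the strand leaving it along each of its four edges never returns to it. This does not depend on its own state.

\begin{proposition}\label{gibbs}
Under $\PP$, condition on the undirected network and on the states outside a finite set of junctions. Then the states in that set are uniform among those that create no finite loop.
\end{proposition}

\begin{proof}
Consider first one junction $s$. The measure $\bP_Q$ is invariant under $\sigma_s\mapsto-\sigma_s$ on the set where neither state has a loop inside $Q$. The $\bP_Q$-probability that this flip creates a loop not contained in $B(o,r)$ is at most a sum of four terms of the form in Lemma \ref{small}. Use \eqref{wired} and then let $r\to\infty$. It follows that $\PP$ is invariant under the flip on the event that $s$ is mixed.

Now regard $\sigma_s$ as one of the three pairings of the four edges. Let $\iota_s$ be the pairing that puts the two incoming edges together. On the torus, given the undirected network and the other states, exactly two pairings form a single circuit, and these are $\sigma_s$ and $\iota_s$. By \eqref{unif} the pair $(\sigma_s,\iota_s)$ is conditionally exchangeable, and this passes to the limit.

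If $s$ is not mixed, then $\sigma_s$ and $\iota_s$ are the two pairings that create no loop, and we are done. If $s$ is mixed, the conditional law of $(\sigma_s,\iota_s)$ is also invariant under changing $\sigma_s$ with $\iota_s$ fixed. The two symmetries generate all permutations of the three pairings, so $\sigma_s$ is uniform.

It remains to connect any two loop-free states on a finite set by loop-free changes at single junctions. At a given junction, each of the two states forbids at most one of the three pairings. So both can be changed to a common pairing there. Induction on the size of the set finishes the proof.
\end{proof}

Forget the directions, and give each strand a new direction by an independent fair coin. Call the resulting law $\vec\PP$. The number of strands meeting a cube $Q$ is determined by the states outside $Q$. So, by Proposition \ref{gibbs}:
\begin{equation}\label{dgibbs}
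\parbox{0.86\textwidth}{Under $\vec\PP$, given the directed network and the states outside $Q$, the states in $Q$ have law $\bP_\cA$. Here the junctions outside $Q$ are split, and $\cA$ is the finite set of arcs that lie on a strand between two visits to $Q$.}
\end{equation}
The proof of \eqref{wired} applies to these sets $\cA$. Hence \eqref{wired} also holds for $\vec\PP$ and for almost all of its ergodic components.

\subsection{The random walk on the network}
We first extend Lemma \ref{det}(i) to infinite volume.

\begin{lemma}\label{psd}
Let $f$ be a finitely supported function on the arcs, determined by the directed network. Then $\vec\EE\sum_\eta f(\eta)^2\le C\,\vec\EE N(f)$.
\end{lemma}

\begin{proof}
Let $\theta=\nabla\Delta^{-1}\bar f$. Let $\zeta$ be a cutoff that equals one on $B(o,M)$, vanishes outside $B(o,2M)$, and has gradient $O(1/M)$. For large $M$, the function $\psi=\operatorname{div}(\zeta\theta)-\bar f$ is bounded by $C\|f\|_1M^{-d}$. Put $f_M=f+\sum_z\psi(z)1_{a(z)}$.

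The flow $\zeta\theta$ has finite support. So the argument for \eqref{dual} shows that, for \emph{every} $g$, $\langle f_M,g\rangle^2$ is at most $CN(f)$ times the Dirichlet form of $g$ in a sufficiently large cube $Q$. Hence $\langle f_M,G_\cA f_M\rangle\le CN(f)$ for the set $\cA$ in \eqref{dgibbs}. Its paths lie on distinct strands. By Lemma \ref{det}(i), the conditional expectation of $\sum_\eta f_M(\eta)^2$ given the directed network is at most $CN(f)$.

Now $\|f_M-f\|_1$ is bounded in $M$. Moreover $\max_\eta|(f_M-f)(\eta)|\to0$ in probability, by \eqref{zero} and the uniform integrability of $\#\{z:a(z)=a\}$. So $\sum_\eta f_M(\eta)^2\to\sum_\eta f(\eta)^2$ in probability, and Fatou's lemma applies.
\end{proof}

Let $J(z)$ be the sum of one coordinate of $\xi(a)$ over the arcs located at $z$.

\begin{proposition}\label{stream}
Under $\vec\PP$, $J$ is the divergence of a stationary flow $\Theta$ that lies in $L^p$ for some $p>2$.
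\end{proposition}

\begin{proof}
Let $\nu$ be the spectral measure of the uncentred field $J$. Fix a smooth, compactly supported $\phi\ge0$ that is not identically zero, and put $\phi_R=\phi(\cdot/R)$. For $a$ located at $z$, let $f(a)$ be $\phi_R(z)$ times the chosen coordinate of $\xi(a)$.

Reversing a strand changes the sign of $f(\eta)$, and the directions are independent. By Lemma \ref{psd},
\[
cR^{2d}\,\nu(|k|\le c/R)\le\vec\EE\Big(\sum_z\phi_R(z)J(z)\Big)^2=\vec\EE\sum_\eta f(\eta)^2\le C\,\vec\EE N(f).
\]
Fix a small $\kappa>0$. The sites with $\varrho_z>R^\kappa$ contribute $O(1)$ to $\vec\EE N(f)$, by \eqref{crude}, H\"older's inequality and the moments of $\varrho$. For the other sites we use $\vec\EE\sum_z|f|(z)^2\le CR^d$ and
\[
\vec\EE\sum_z|\theta(z)|^2\le C\iint\frac{|\hat\phi_R(q-k)|^2}{|q|^2}\,dq\,\nu(dk)\le CR^d\int\frac{\nu(dk)}{|k|^2+R^{-2}}.
\]
Therefore, for small $r$,
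\[
\nu(|k|\le r)\le Cr^{d-\kappa}\Big(1+\int\frac{\nu(dk)}{|k|^2+r^2}\Big).
\]
Suppose that $\nu(|k|\le r)\le Cr^b$ with $b<2$. Then the same bound holds with $b$ replaced by $b+d-2-\kappa$. If instead $b>2$, the integral is bounded, and we obtain the exponent $d-\kappa$. Start from $b=0$ and choose $\kappa$ so that the value $2$ is avoided. Since $d\ge3$, we arrive at $\nu(|k|\le r)\le Cr^{5/2}$.

Let $p_t$ be the kernel of $e^{t\Delta}$ on $\Z^d$. For $t\ge1$, the field $\nabla p_t*J$ has $L^2$ norm at most $Ct^{-9/8}$ and $L^4$ norm at most $Ct^{-1/2}$. By interpolation, $\Theta=-\int_0^\infty\nabla p_t*J\,dt$ converges in $L^p$ for some $p>2$. Its divergence is $J$.
\end{proof}

From now on we replace $\vec\PP$ by one of its ergodic components, and take $\eps\in\{1,\frac12,\frac13,\dots\}$. Almost every component inherits the moment bounds, \eqref{wired}, Theorem \ref{strands}, Lemma \ref{small} and Proposition \ref{stream}. Its undirected version is an ergodic component of the undirected law, so it satisfies Proposition \ref{gibbs}. The independence of the directions is not needed again.

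Write $\PP^*$ for the Palm law, seen from a typical arc. It is stationary both for the shift along the strand and for the random walk $(a_n)$ on $\cN_\eps$. Let $S_n=\sum_{j<n}\xi(a_j)$.

\begin{proposition}\label{clt}
Under $\PP^*$, $S_n/\sqrt n$ converges to a centred Gaussian with a positive definite covariance $\Sigma_\eps$.
\end{proposition}

\begin{proof}
We work with one coordinate of $\xi$ at a time, in $L^2(\PP^*)$, where $\cE$ now denotes the stationary Dirichlet form. Mass transport turns \eqref{ell} into $\vec\EE[\varrho_o^{-1}(D_og)^2]\le C\cE(g)$. Summation by parts as in \eqref{dual}, with the flow $\Theta$, gives
\[
|\langle\xi,g\rangle|\le C\sqrt{\cE(g)}
\]
for stationary $g$ with all moments. Here we used that $\varrho\,|\Theta|^2$ is integrable.

Let $g_\lambda=(\lambda+1-P)^{-1}\xi$. Then $\lambda\|g_\lambda\|^2+\cE(g_\lambda)=\langle\xi,g_\lambda\rangle$, so both terms on the left are bounded. Write $S_n$ as a martingale plus $g_\lambda(a_0)-g_\lambda(a_n)+\lambda\sum_{j<n}g_\lambda(a_j)$, and take $\lambda=1/n$. This gives $\EE^*|S_n|^2\le Cn$.

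There are convex combinations $g^{(i)}$ of the $g_\lambda$, with $\lambda\to0$, that are Cauchy for $\cE$. Since the network is connected, their differences converge to those of a function $\chi$ on the arcs. It has stationary increments and satisfies $(1-P)\chi=\xi$. Thus $S_n+\chi(a_n)-\chi(a_0)$ is a martingale with stationary, square-integrable increments.

These increments are ergodic. Indeed, a $P$-invariant function is constant on the connected network, hence translation invariant, hence constant. So the martingale satisfies the central limit theorem.

By the Cauchy--Schwarz inequality, $D_o(\chi-g^{(i)})\to0$ in $L^1$. As each $g^{(i)}$ is stationary,
\begin{equation}\label{sub}
\vec\EE\,|\chi(a(z))-\chi(a(o))|=o(|z|).
\end{equation}
Fix $\kappa>0$ and a large $M$, and put $R=M\sqrt n$. By \eqref{sub}, the expected number of arcs in $B(o,2R)$ at which $\chi$ differs from $\chi(a(o))$ by more than $\kappa\sqrt n$ is $o(R^d)$. By stationarity we may average the starting arc over $B(o,R)$. The walk preserves counting measure, and $a_n$ lies in $B(o,2R)$ except with probability $O(M^{-2})$. It follows that $(\chi(a_n)-\chi(a_0))/\sqrt n\to0$ in probability. This proves the convergence.

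Finally, suppose that $k\cdot\Sigma_\eps k=0$. Then $k\cdot(\text{position of the tail of }a+\chi(a))$ is constant on the network. By \eqref{sub}, $k=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
It suffices to prove the theorem, with a deterministic $\Sigma$, for the undirected version of our ergodic component, with the strand traced in a uniformly chosen direction. Indeed, under $\PP$ the direction at $o$ is uniform given the undirected configuration.

\medskip\noindent\emph{Step 1: a geometric time.}
Fix the directed network, a cube $Q$ and an arc $y\in Q$. Sample the state from $\bP_Q$, form $\cN_\eps$, and let $G^\eps_Q$ be its Green function. Given $\cN_\eps$, the states of the kept junctions follow the law $\bP_Q$ of $\cN_\eps$.

Any loop that they can create passes through a kept junction. Apply Lemma \ref{det}(i) to $\cN_\eps$, and average over the sample and the kept set. For every $r$ this gives
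\[
\bE\big[G^\eps_Q(y,y)-1\big]\le\m_Q\big(y\in\mathcal C,\ \mathcal C\not\subset B(o,r)\big)+C\eps r^dG_Q(y,y).
\]
Let $\delta_\eps$ be the $\PP^*$-expectation of the supremum over $Q$ of the left side. This supremum is at most $CN(1_y)$, which is integrable. By Lemma \ref{small} and dominated convergence, $\delta_\eps\to0$ as $\eps\to0$. By \eqref{wired}, the walk on $\cN_\eps$ returns to its starting arc with probability at most $\delta_\eps$.

Now put each arc of $Q$ into $Y$ independently with probability $h$. Apply Lemma \ref{det}(iii) in $\cN_\eps$ to the real and imaginary parts of $p(y)=e^{-ik\cdot y^-}$ and $f(y)=e^{ik\cdot y^-}$, where $y^-$ is the position of the tail of $y$. Take expectations, divide by the expected size of $Y$, and let $Q$ grow. Both sums consist of terms that can be approximated by local functions, so \eqref{wired} applies. We obtain
\[
\big|\EE^*e^{ik\cdot X_\tau}-\EE^*e^{ik\cdot S_{\tau'}}\big|\le C(\lambda+\delta_\eps/\lambda).
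\]
Here $\tau$ is an independent geometric time of parameter $h$. The time $\tau'$ is the first positive time at which the walk, started in $Y$, visits $Y$.

We can couple $\tau'$ with $\tau$ by using the coin tossed at the first visit to an arc to decide whether it belongs to $Y$. The two times then agree unless the walk returns to its start or $a_\tau$ has been visited before. By stationarity, each of these events has probability at most $\delta_\eps$.

Choose $\lambda=\sqrt{\delta_\eps}$ and use Proposition \ref{clt}. For small $\eps$ and all $k$,
\begin{equation}\label{geo}
\limsup_{h\to0}\Big|\EE^*e^{i\sqrt h\,k\cdot X_\tau}-\frac1{1+\frac12k\cdot\Sigma_\eps k}\Big|\le C\sqrt{\delta_\eps},
\end{equation}
where $C$ is an absolute constant. So the functions $(1+\frac12k\cdot\Sigma_\eps k)^{-1}$ are Cauchy as $\eps\to0$, uniformly in $k$. Since $k$ can be rescaled, the ratios $(k\cdot\Sigma_\eps k)/(k\cdot\Sigma_{\eps'}k)$ tend to one uniformly in $k\neq0$. Hence $\Sigma_\eps$ converges to a finite, positive definite matrix $\Sigma$. The expectation in \eqref{geo} converges to $(1+\frac12k\cdot\Sigma k)^{-1}$.

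\medskip\noindent\emph{Step 2: a fixed time.}
Let $\varphi_n(t)=\EE^*\exp(ik\cdot X_{\lfloor nt\rfloor}/\sqrt n)$. Step 1 with $h=\beta/n$ shows that the Laplace transform of $\varphi_n$ converges, at every $\beta>0$, to that of $e^{-tk\cdot\Sigma k/2}$.

For $m\le1/h$, write $X_m=X_{m+\tau}-(X_{m+\tau}-X_m)$. By stationarity, $\PP^*(|X_m|>2u)\le C\,\PP^*(|X_\tau|>u)$. Taking $\beta$ large shows that the functions $\varphi_n$ are asymptotically equicontinuous. Therefore
\begin{equation}\label{one}
\varphi_n(t)\longrightarrow e^{-tk\cdot\Sigma k/2}.
\end{equation}
The limit is real, so \eqref{one} also holds for the reversed strand. From here on, $\PP^*$ is the Palm law of the undirected configuration, seen from an edge with a uniformly chosen direction.

\medskip\noindent\emph{Step 3: the shift along the strand is ergodic.}
Fix a bounded local function. Its ergodic averages along the past and along the future of a directed strand agree almost surely.

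At a mixed junction we can change the state so as to join a half of one strand to either half of the other. This does not affect the averages along these halves. By Proposition \ref{gibbs} the new configuration is again typical, so the averages along the two strands are equal, in both directions.

The network is connected and has more than one strand. Hence mixed junctions exist, and all strands have the same average. This average is translation invariant, so it is constant. The argument is unchanged if we include the marks that decide which junctions are kept.

\medskip\noindent\emph{Step 4: positivity.}
Let $F$ be a bounded Lipschitz function of finitely many positions of a path. Let $F_n^\pm$ be its value on the path $t\mapsto X_{\pm\lfloor nt\rfloor}/\sqrt n$. By reversal symmetry, $B_n(F,G)=\EE^*[F^-_n\overline{G^+_n}]$ is a Hermitian form. We claim that
\begin{equation}\label{pos}
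\liminf_{n\to\infty}B_n(F,F)\ge0.
\end{equation}
Assume that $|F|\le1$. Fix $\ell$ and keep junctions with probability $4^{-\ell-2}$. Call a kept junction \emph{active} if no other kept junction lies within graph distance $\ell$, and no strand returns to it within $\ell$ steps. Changing the state of an active junction does not change the set of active junctions. Let $q_\ell$ be the probability that a typical active junction is not mixed. Since mixed junctions have positive density, $q_\ell\to0$ as $\ell\to\infty$.

The active junctions and the pieces of strand between them form a $4$-regular graph. Give its directed edges their Palm law, and define the following operators on $L^2$.
\begin{itemize}
\item $I$ reverses an edge.
\item $\Pi$ averages over the four edges with the same tail.
\item $T=I(4\Pi-1)/3$ is the transition operator of the non-backtracking walk.
\item $U$ is the shift to the next edge along the strand.
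\end{itemize}
Let $\Phi(e)$ be the value of $F$ on the rescaled half-strand that starts with $e$. A shift by a fixed number of steps changes $F_n^\pm$ by $o(1)$ in probability. So Step 3 and the mean ergodic theorem give, for fixed $\ell$ and $j$,
\[
\langle I\Phi,U^j\Phi\rangle=B_n(F,F)+o(1).
\]

Next we show that
\begin{equation}\label{nb}
|\langle I\Phi,T^j\Phi\rangle-\langle I\Phi,U^j\Phi\rangle|\le Cjq_\ell .
\end{equation}
Follow the strand through $j$ active junctions. On reaching one that is mixed, resample its state uniformly before continuing. By Proposition \ref{gibbs}, each resampling preserves the law of the configuration.

Except with probability $2jq_\ell$, each of the $j$ junctions is mixed both when it is reached and in the final configuration. On this event our route is a non-backtracking walk, driven by choices independent of the original configuration. Moreover, the half-strands before and after the route avoid the $j$ junctions, so they are the same in the original and the final configuration. This proves \eqref{nb}.

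Now let $\Psi=m^{-1}\sum_{j<m}T^j\Phi$, so that $\|T\Psi-\Psi\|\le2/m$. Since
\[
\|\Psi\|^2-\|T\Psi\|^2=\tfrac89\|(1-\Pi)\Psi\|^2,
\]
we get $\|(1-\Pi)\Psi\|\le Cm^{-1/2}$. It follows that $\|I\Psi-\Psi\|\le Cm^{-1/2}$. Using $T^*=ITI$,
\[
\frac1{m^2}\sum_{j,j'<m}\langle I\Phi,T^{j+j'}\Phi\rangle=\langle I\Psi,\Psi\rangle\ge-Cm^{-1/2}.
\]
Hence $\liminf_nB_n(F,F)\ge-Cm^{-1/2}-Cmq_\ell$. Letting $\ell\to\infty$ and then $m\to\infty$ proves \eqref{pos}.

\medskip\noindent\emph{Step 5: independent increments.}
Fix $t$ and $k$. Let $b=e^{-tk\cdot\Sigma k/2}$, and let $G$ be the function $x(\cdot)\mapsto e^{ik\cdot x(t)}-b$ of a path. By stationarity and \eqref{one},
\[
B_n(G,G)\longrightarrow b^2-2b^2+b^2=0 .
\]
By \eqref{pos}, every subsequential limit of $B_n$ on the span of $F$ and $G$ is positive semidefinite. So the Cauchy--Schwarz inequality gives $B_n(F,G)\to0$ for every $F$.

In other words, an increment of the rescaled strand is asymptotically Gaussian and independent of any finite collection of earlier increments. Stationarity and induction on the number of increments give the Brownian finite-dimensional distributions. Averaging over the ergodic components proves the theorem. If the undirected configuration is ergodic, then so is the undirected network with its state, and $\Sigma$ is deterministic. \qed

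\section{Appendix}

Here we prove Lemma \ref{det}. For a junction $s$ with incoming arcs $a,a'$ and outgoing arcs $b,b'$, put $u_s=(1_a-1_{a'})/\sqrt2$ and $v_s=(1_b-1_{b'})/\sqrt2$. Then
\[
P_\sigma=P+\sum_s\sigma_su_sv_s^{\mathsf T}.
\]
Each sign enters through a matrix of rank one. So every minor of a fixed matrix minus $P_\sigma$ is affine in each sign, and its average over fair signs is obtained by replacing $P_\sigma$ with $P$.

\begin{proof}[Proof of (i)]
Restrict all matrices to $\cA$. The determinant of $1-P_\sigma$ is one if there is no loop, and zero otherwise. The $(a,b)$ entry of its adjugate is $1\{a\to b\}$ if there is no loop, $1\{a,b\in\mathcal C\}$ if there is exactly one, and zero otherwise. Averaging gives the formula for $G_\cA$. The inequality follows because the term with $\m_\cA$ is positive semidefinite and
\[
2\sum_{a\to b}f(a)f(b)=\sum_\eta f(\eta)^2+\|f\|_2^2.\qedhere
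\]
\end{proof}

\begin{proof}[Proof of (ii)]
Extend $G_\cA$ by zero, and put $K_{st}=v_s^{\mathsf T}G_\cA u_t$. Averaging the determinant over the signs outside $S$ gives
\[
\bP_\cA(\sigma_S=\tau)=2^{-|S|}\det\big(\delta_{st}-\tau_sK_{st}\big)_{s,t\in S}.
\]
The matrix $K$ is a contraction. To see this, let $u$ be a combination of the $u_t$ and let $g=G_\cA u$. Then $g=1_\cA(Pg+u)$, and $Pg$ is orthogonal to $u$. Therefore
\[
\|g\|^2\le\|Pg\|^2+\|u\|^2=\|g\|^2-\sum_s(v_s^{\mathsf T}g)^2+\|u\|^2 .
\]
Let $K'$ be the corresponding matrix for $\cA\setminus Y$. The difference $G_\cA-G_{\cA\setminus Y}$ has rank at most $|Y|$, so $\sum_{s,t}(K_{st}-K'_{st})^2\le4|Y|$. Finally, $t_S\le C_k\max_{s,t\in S}|K_{st}-K'_{st}|$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\cA'=\cA\setminus Y$. A \emph{source} is an arc outside $\cA'$ that enters a node incident to $\cA$. A \emph{sink} is such an arc that leaves one. The map $\pi$ is a bijection from sources to sinks.

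The product of $\det(1-P)_{\cA'}$ and $H(y,y')$ is, up to sign, a minor of $1_{\cA'}-P$. The corresponding minor for a state is $1\{\pi(y)=y'\}$ if there is no loop in $\cA'$, and zero otherwise. Hence $\bP_{\cA'}(\pi(y)=y')=H(y,y')$.

The same holds after some junctions have been revealed and split. So $Hf(y)$ is a martingale under revealing, and its sum over all sources is constant.

Reveal the paths from the arcs of $Y$ one after another, junction by junction. Suppose that the path from $y$ reaches an unrevealed junction by the arc $a$, and let $a'$ be the other incoming arc. By the resolvent identity, revealing this junction changes $Hf(y')$ by
\[
c\,\big(\Gamma(y',a)-\Gamma(y',a')\big).
\]
Here $\Gamma(y',\cdot)$ is the expected number of visits of the walk from the source $y'$ before absorption, and $c$ does not depend on $y'$.

For $y'\ne y$ we have $\Gamma(y',a)=0$, because the route leading to $a$ has already been revealed. So the changes at all sources other than $y$ have the same sign. They add up to $-\Delta$, where $\Delta$ is the change of $M=Hf(y)$. It follows that the martingale $W=\sum_{y'}p(y')Hf(y')$ changes by at most $2|\Delta|$.

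Let $|\lambda|\le1/36$. The increment $x$ of $\lambda W-9\lambda^2M^2$ satisfies $|x|\le3|\lambda\Delta|\le1$ and has conditional mean $-9\lambda^2\bE\Delta^2$. Since $e^x\le1+x+x^2$, the process $\exp(\lambda W-9\lambda^2M^2)$ is a supermartingale while this path is revealed. As $|M|\le1$, each path contributes at most a factor $e^{9\lambda^2}$. With $\Xi=\sum_yp(y)f(\pi(y))$ we conclude that
\[
\bE_{\cA'}\exp\Big(\lambda\Big(\Xi-\sum_yp(y)Hf(y)\Big)\Big)\le e^{9\lambda^2|Y|}.
\]

By (i), deleting one arc $y$ from $\cA$ multiplies the probability of having no loop by $G_\cA(y,y)$. Deleting arcs decreases the Green function. Hence $\bP_\cA\le\prod_{y\in Y}G_\cA(y,y)\cdot\bP_{\cA'}$. Jensen's inequality, applied with $\lambda$ and $-\lambda$, gives the claim.
\end{proof}

\end{document}
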